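\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\bary}{\operatorname{bar}}
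\newcommand{\id}{\operatorname{id}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Simplicial volume of locally symmetric spaces in all ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented locally symmetric space of noncompact type and of
dimension $n$, normalized so that $\Ric=-g$. Denote by $\|M\|$ its simplicial
volume. We prove that if $M$ has no local factor $\SL_3(\R)/\SO_3$, then
$$
c^n\sqrt{n!}\ \le\ \frac{\|M\|}{\Vol(M)}\ \le\ \sqrt{n!}\,,
$$
where $c>0$ is an absolute constant. It depends neither on the dimension, nor
on the rank, nor on the number of factors. If the universal cover is
irreducible and $n$ is large, one can take $c=1/16$. In particular, this
determines, up to an exponential factor, the simplicial volume of compact
quotients of $\SL_m(\R)/\SO_m$ and of the Siegel spaces as the rank tends to
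infinity. As a consequence, the locally symmetric metric minimizes the
normalized volume entropy up to an absolute multiplicative constant.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The simplicial volume $\|M\|$ of a closed oriented manifold is the
$\ell^1$-seminorm of its real fundamental class. Gromov \cite{Gromov}
introduced it to obtain homotopy invariant lower bounds for Riemannian volume
and volume entropy. By the proportionality principle
\cite{Gromov,Thurston,Loh}, the ratio
$$
\sigma(X)=\|M\|/\Vol(M)
$$
depends only on the Riemannian universal cover $X$ of $M$. Every symmetric
space $X$ of noncompact type has a closed oriented quotient \cite{Borel}, so
$\sigma(X)$ is defined for all of them. Finding the size of this constant is a
basic problem of the theory.

For real hyperbolic space, $\sigma(X)$ is the reciprocal of the volume of the
regular ideal simplex \cite{Gromov,Thurston,HM}. Bucher-Karlsson
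\cite{Bucher08} computed it for $\HH^2\times\HH^2$. Explicit lower bounds in
rank one follow from Inoue--Yano \cite{IY}, and Pieters \cite{Pieters} gave
two-sided bounds for the complex hyperbolic plane.

In higher rank, even positivity was a conjecture of Gromov. It was proved by
Lafont--Schmidt \cite{LS}, who combined the barycenter method of
Besson--Courtois--Gallot \cite{BCG95} with a Jacobian estimate of
Connell--Farb \cite{CF}. The space $\SL_3(\R)/\SO_3$ was treated by
Bucher-Karlsson \cite{Bucher07}. These results give a positive constant for
each $X$, but they do not say how it behaves as the rank grows. In the other
direction, the smoothing inequality of \cite{Gromov}, in the form given in
\cite{BCG91}, yields $\sigma(X)\le n!$ when $n=\dim X$ and $\Ric=-g$.

In this paper we determine the order of $\sigma(X)$, up to a factor
exponential in $n$, with no restriction on the rank.

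The main difficulty is in the lower bound. The Hessian of a Busemann function
vanishes along a maximal flat, so the Jacobian of the barycenter map is a
quotient of two determinants which may both be arbitrarily small. In
\cite{CF} the small eigenvalues are matched against each other, with constants
that depend on $X$. To control $\sigma(X)$ one needs constants which stay
exponential in $n$ when the rank is as large as $\sqrt n$. A second difficulty
appears for products. The inequality $\|M_1\times M_2\|\ge\|M_1\|\|M_2\|$ of
\cite{Gromov} loses a superexponential factor when it is applied many times.

We deal with the first difficulty by carrying out the matching with the Lie
bracket, at a cost which is polynomial in $n$ for each direction of the flat.
We deal with the second by representing the volume classes of all the factors
by decomposable forms on one simplex, and integrating their wedge product.

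Throughout, symmetric spaces are of noncompact type and are normalized so that
$\Ric=-g$. We write $n$ for the dimension and $r$ for the rank, and put
$$
F_n=\tfrac12\vol(S^n),
$$
where $S^n$ is the unit sphere. By Stirling's formula,
\begin{equation}\label{eq:stirling}
F_n=(2\pi)^{n/2}\,(n!)^{-1/2}\,n^{O(1)}.
\end{equation}

\begin{theorem}[Irreducible spaces]\label{thm:irr}
Let $X$ be an irreducible symmetric space of dimension $n\ge1024$ and of
rank $r$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item \textbf{Explicit bound.}
$$
\sigma(X)\ \ge\ \frac1{eF_n}\Bigl(\frac4{25}\Bigr)^{n}
\bigl(800\,e\,n^{17/2}\bigr)^{-r}.
$$
\item \textbf{Order of growth.} There is an absolute constant $n_0$ such that,
if $n\ge n_0$, then
$$
16^{-n}\sqrt{n!}\ \le\ \sigma(X)\ \le\ \sqrt{n!}\,.
$$
\end{enumerate}
\end{theorem}

The second theorem allows any number of factors of any dimensions.

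\begin{theorem}[Arbitrary symmetric spaces]\label{thm:all}
There is an absolute constant $c>0$ with the following property. Let $X$ be a
symmetric space of dimension $n$, and let $k$ be the number of its irreducible
factors isometric to $\SL_3(\R)/\SO_3$. Then
$$
c^n\sqrt{(n-5k)!}\ \le\ \sigma(X)\ \le\ \sqrt{n!}\,.
$$
In particular, if $k=0$, then $c^n\sqrt{n!}\le\sigma(X)\le\sqrt{n!}$.
\end{theorem}

For a closed Riemannian manifold $Y$, let $h(Y)$ denote its volume entropy,
that is, the exponential growth rate of the volume of balls in its universal
cover.

\begin{corollary}[Entropy and Ricci curvature]\label{cor:entropy}
Let $M$ be a closed oriented quotient of an $n$-dimensional symmetric space
with no factor $\SL_3(\R)/\SO_3$. Let $Y$ be a closed connected oriented
Riemannian $n$-manifold, and let $f:Y\to M$ be continuous. Then
$$
h(Y)^n\Vol(Y)\ \ge\ c^n\,|\deg f|\;h(M)^n\Vol(M).
$$
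If $\Ric_Y\ge-g_Y$, then also $\Vol(Y)\ge c^n\,|\deg f|\Vol(M)$. Here $c$ is
the constant of Theorem~\ref{thm:all}.
\end{corollary}

The minimal entropy conjecture predicts that the quantity $h\cdot\Vol^{1/n}$
on $M$ is minimized by a locally symmetric metric. This was proved in rank one
in \cite{BCG95}, and for products of rank one spaces in \cite{CF2,Merlin}. In
general, \cite{CF,LS} give inequalities whose constants depend on $X$.
Corollary~\ref{cor:entropy} shows that the prediction is correct up to the
absolute factor $c$.

\begin{remark*}[Sharpness]
The regular ideal simplex in curvature $-1$ has volume asymptotic to
$e\sqrt n/n!$; see \cite{HM}. In our normalization this gives
$\sigma(\HH^n)=e^{-n/2}\sqrt{n!}\,n^{O(1)}$. Hence the exponential factor in
the theorems cannot be removed. We do not determine its best value.
\end{remark*}

We now outline the argument for an irreducible space. The proof of
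Theorem~\ref{thm:all} uses the same forms, together with a separate
construction for the hyperbolic plane.

\begin{proof}[Sketch of the proof of Theorem~\ref{thm:irr}]
The upper bound comes from a second moment estimate in Gromov's smoothing
argument; see Proposition~\ref{prop:upper}. For the lower bound we construct a
cocycle of small norm which represents the volume class.

\begin{itemize}[leftmargin=1.5em,itemsep=5pt]
\item
An $n$-simplex carries a spherical metric of total volume $F_n$. If the volume
class is represented by a form of pointwise norm at most $J$ on every simplex,
then $\sigma(X)\ge1/(JF_n)$; see Proposition~\ref{prop:product}. By
\eqref{eq:stirling}, it remains to find a form for which $J$ is at most
exponential in $n$.

\item
We take the pullback of the volume form by a barycenter map. Its norm is at
most $\sqrt{\det H}/\det T$, where $H$ is the second moment of the gradients of
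certain Busemann functions and $T$ is the average of their Hessians. We choose
the direction of these Busemann functions at random in a Cartan subspace.
Lemma~\ref{lem:direction} shows that, for a suitable choice, the nonzero
eigenvalues of each Hessian have geometric mean at least $4/(25\sqrt n)$.

\item
At most $r$ eigenvalues of $T$ are very small. Suppose that $v$ is one of the
corresponding eigenvectors. Then $v$ almost commutes with most of the
gradients $b$. The identity
$$
\langle[v,[v,w]],b\rangle=\langle[v,w],[v,b]\rangle
$$
shows that $H$ is small on the vectors $[v,[v,w]]$. A count of roots then
produces two small eigenvalues of $H$ for each small eigenvalue of $T$; see
Lemma~\ref{lem:tau} and Proposition~\ref{prop:det}.

\item
Each of these at most $r$ cancellations costs a fixed power of $n$. Since
$r\le\sqrt{2n}$, their total cost is $e^{o(n)}$. We obtain
$J\le(25/4)^ne^{o(n)}$, and $\frac{25}4\sqrt{2\pi}<16$.\qedhere
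\end{itemize}
\end{proof}

\section{Differential forms on simplices and simplicial volume}\label{sec:2}

This section contains the estimates which are common to both theorems. They
hold for arbitrary closed manifolds.

\emph{Forms on the full simplex.}
Let $\Gamma$ be a discrete group, and let $P(\Gamma)$ be the set of finitely
supported probability measures $a=(a_\gamma)$ on $\Gamma$. It is the union of
the closed simplices $P(S)$ over the finite subsets $S\subset\Gamma$. A
\emph{form} on $P(\Gamma)$ is a family of smooth forms on these simplices
which is compatible with inclusions; compare \cite{Dupont}. A tuple
$\boldsymbol\gamma=(\gamma_0,\ldots,\gamma_q)$ defines an affine map
$$
\iota_{\boldsymbol\gamma}:\Delta^q\longrightarrow P(\Gamma),\qquad
\iota_{\boldsymbol\gamma}(t)=\sum_{j=0}^qt_j\delta_{\gamma_j}.
$$
For a $d$-form $\omega$ we put
$c_\omega(\gamma_0,\ldots,\gamma_d)=\int_{\Delta^d}\iota_{\boldsymbol\gamma}^*\omega$.

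Let $M$ be a closed connected oriented smooth $d$-manifold with fundamental
group $\Gamma$. For an invariant cocycle $u:\Gamma^{d+1}\to\R$, we write
$\langle u,[M]\rangle$ for its value on the image of the fundamental class in
$H_d(\Gamma;\R)$. We use Gromov's duality formula
\begin{equation}\label{eq:duality}
\|M\|=\sup\bigl\{|\langle u,[M]\rangle|:\ \|u\|_\infty\le1\bigr\},
\end{equation}
where $u$ ranges over alternating invariant cocycles; see
\cite{Gromov,Frigerio}.

A locally finite, smooth, equivariant partition of unity on $\widetilde M$,
indexed by $\Gamma$, is the same as a smooth equivariant map
$p:\widetilde M\to P(\Gamma)$. If $\omega$ is a closed invariant $d$-form, then
$p^*\omega$ descends to $M$. We define the \emph{period} of $\omega$ by
$\per(\omega)=\int_Mp^*\omega$.

\begin{lemma}\label{lem:period}
Let $\omega$ be a closed invariant $d$-form on $P(\Gamma)$. Then $c_\omega$ is
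an alternating invariant cocycle, and
$$
\per(\omega)=\langle c_\omega,[M]\rangle.
$$
In particular, the period does not depend on $p$. If $c_\omega$ is bounded,
then $|\per(\omega)|\le\|M\|\,\|c_\omega\|_\infty$.
\end{lemma}

\begin{proof}
The cochain $c_\omega$ is clearly alternating and invariant, and it is a
cocycle by Stokes' theorem. Take a smooth triangulation of $M$. Assign an
element of $\Gamma$ to each vertex of $\widetilde M$, equivariantly, and extend
affinely to a map $p':\widetilde M\to P(\Gamma)$. The sum of the integrals of
$p'^*\omega$ over the oriented $d$-simplices of $M$ is
$\langle c_\omega,[M]\rangle$, by the definition of this pairing. The homotopy
$(1-s)p+sp'$ is equivariant, and it is smooth on the product of each simplex
with $[0,1]$. Stokes' theorem therefore gives the stated equality. The last
assertion follows from \eqref{eq:duality}.
\end{proof}

\emph{The size of a form.}
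We equip the interior of $\Delta^q$ with the metric
$$
|u|_t^2=\sum_{j=0}^q\frac{u_j^2}{t_j}\qquad\Bigl(\sum_ju_j=0\Bigr).
$$
This is the spherical metric used in \cite{BCG91,LS}, up to scale. Indeed, the
map $t\mapsto(2\sqrt{t_j})_j$ is an isometry onto an open orthant of the sphere
of radius two. Thus $\Delta^q$ has volume $2^q\cdot2^{-q-1}\vol(S^q)=F_q$. By
the Cauchy--Schwarz inequality, for real numbers $f_0,\ldots,f_q$ we have
\begin{equation}\label{eq:covector}
\Bigl|\sum_jf_j\,dt_j\Bigr|_t\ \le\ \Bigl(\sum_jt_jf_j^2\Bigr)^{1/2}.
\end{equation}

We say that a $d$-form $\omega$ on $P(\Gamma)$ has \emph{size at most $J$} if,
for every tuple $\boldsymbol\gamma$ of any length and every interior point $t$
of the corresponding simplex, one can write
$$
(\iota_{\boldsymbol\gamma}^*\omega)_t=\lambda\,\ell_1\wedge\cdots\wedge\ell_d,
\qquad|\lambda|\le J,\quad|\ell_1|_t,\ldots,|\ell_d|_t\le1.
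$$
It is part of the definition that the form is decomposable at each point. This
is what makes the size behave well under products.

\begin{proposition}\label{prop:product}
For $1\le i\le m$, let $M_i$ be a closed connected oriented $n_i$-manifold
with fundamental group $\Gamma_i$. Let $\omega_i$ be a closed invariant
$n_i$-form on $P(\Gamma_i)$ of size at most $J_i$. Put $n=n_1+\cdots+n_m$.
Then
$$
\|M_1\times\cdots\times M_m\|\ \ge\ \frac1{F_n}\prod_{i=1}^m
\frac{|\per(\omega_i)|}{J_i}.
$$
\end{proposition}

\begin{proof}
Put $\Gamma=\Gamma_1\times\cdots\times\Gamma_m$. Let
$\pi_i:P(\Gamma)\to P(\Gamma_i)$ send a measure to its $i$th marginal, and set
$$
\omega=\pi_1^*\omega_1\wedge\cdots\wedge\pi_m^*\omega_m.
$$
This is a closed invariant $n$-form. Choose smooth equivariant maps
$p_i:\widetilde M_i\to P(\Gamma_i)$, and let $p(x_1,\ldots,x_m)$ be the product
of the measures $p_i(x_i)$. Then $\pi_ip(x_1,\ldots,x_m)=p_i(x_i)$, and
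Fubini's theorem gives $\per(\omega)=\prod_i\per(\omega_i)$.

For a tuple $\boldsymbol\gamma\in\Gamma^{n+1}$, the map
$\pi_i\iota_{\boldsymbol\gamma}$ is the affine map of the projected tuple.
Hence, at an interior point of $\Delta^n$, the form
$\iota_{\boldsymbol\gamma}^*\omega$ is a wedge product of $n$ covectors of norm
at most one, multiplied by a number of absolute value at most $\prod_iJ_i$. By
Hadamard's inequality it is bounded by $\prod_iJ_i$ times the volume form.
Thus $\|c_\omega\|_\infty\le F_n\prod_iJ_i$, and Lemma~\ref{lem:period}
finishes the proof.
\end{proof}

The next proposition supplies the upper bounds. We follow the smoothing
argument of \cite{Gromov,BCG91}, and estimate the determinants which occur in
it by their second moment.

\begin{proposition}\label{prop:upper}
Every closed connected oriented Riemannian $n$-manifold $Y$ satisfies
$$
\|Y\|\ \le\ \sqrt{n!}\,\Bigl(\frac{h(Y)}{\sqrt n}\Bigr)^n\Vol(Y).
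$$
If $\Ric\ge-g$, then $h(Y)\le\sqrt n$, and so $\|Y\|\le\sqrt{n!}\,\Vol(Y)$.
\end{proposition}

\begin{proof}
Put $\Gamma=\pi_1(Y)$, and let $u$ be an alternating invariant $n$-cocycle with
$\|u\|_\infty\le1$. Consider its Whitney form
$$
\omega=\sum_{\gamma_0,\ldots,\gamma_n}u(\gamma_0,\ldots,\gamma_n)\,
a_{\gamma_0}\,da_{\gamma_1}\wedge\cdots\wedge da_{\gamma_n}.
$$
It is invariant. It is closed because, by the cocycle identity,
$u(\gamma_0,\ldots,\gamma_n)$ is a sum of terms each of which is independent of
one of the $\gamma_i$, while $\sum_\gamma da_\gamma=0$. Since
$\int_{\Delta^n}t_0\,dt_1\wedge\cdots\wedge dt_n=1/(n+1)!$ and $u$ is
alternating, we have $c_\omega=u$.

We now choose the map $p$. Fix $s>h(Y)$, $\eps>0$ and $o\in\widetilde Y$. By
\cite{GreeneWu}, there is a smooth function $\varrho$ on $\widetilde Y$ with
$|\varrho-d(o,\cdot)|\le1$ and $|d\varrho|\le1+\eps$. Let $\chi$ be a smooth
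function on $\R$ equal to one on $(-\infty,0]$ and to zero on $[1,\infty)$.
Put
$$
w_\gamma(x)=e^{-s\varrho(\gamma^{-1}x)/2}\,\chi\bigl(\varrho(\gamma^{-1}x)-R\bigr).
$$
The series $\sum_\gamma e^{-s\varrho(\gamma^{-1}x)}$ converges uniformly on
compact sets, since $s>h(Y)$. Its tail controls the terms on which $\chi$ is
not identically one. Hence, for large $R$, we have everywhere
$$
\sum_\gamma w_\gamma^2>0,\qquad
\sum_\gamma|dw_\gamma|^2\le\tfrac14(1+2\eps)^2s^2\sum_\gamma w_\gamma^2.
$$
Set $v_\gamma=w_\gamma/(\sum_{\gamma'}w_{\gamma'}^2)^{1/2}$ and
$p_\gamma=v_\gamma^2$. Radial projection to the unit sphere contracts by at
least the norm of the projected vector. Thus the form
$A=\sum_\gamma dv_\gamma\otimes dv_\gamma$ has trace at most
$\frac14(1+2\eps)^2s^2$.

Using $dp_\gamma=2v_\gamma\,dv_\gamma$ and $\sum_\gamma v_\gamma^2=1$, we obtain
$$
\begin{aligned}
|p^*\omega|
&\le2^n\sum_{\gamma_1,\ldots,\gamma_n}|v_{\gamma_1}\cdots v_{\gamma_n}|\,
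|dv_{\gamma_1}\wedge\cdots\wedge dv_{\gamma_n}|\\
&\le2^n\Bigl(\sum_{\gamma_1,\ldots,\gamma_n}
|dv_{\gamma_1}\wedge\cdots\wedge dv_{\gamma_n}|^2\Bigr)^{1/2}
=2^n\sqrt{n!\det A}.
\end{aligned}
$$
The second step is the Cauchy--Schwarz inequality, and the third is the
Cauchy--Binet formula. Since $\det A\le(\tr A/n)^n$, Lemma~\ref{lem:period}
gives
$$
|\langle u,[Y]\rangle|\le\sqrt{n!}\,\bigl((1+2\eps)s/\sqrt n\bigr)^n\Vol(Y).
$$
Let $\eps\to0$ and $s\to h(Y)$, and apply \eqref{eq:duality}. Finally, if
$\Ric\ge-g$, then Bishop's comparison theorem gives $h(Y)\le\sqrt{n-1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:irr}}\label{sec:3}

In this section $X=G/K$ is irreducible, and $G$ is the identity component of
its isometry group. We call $X$ \emph{exceptional} if it is $\HH^2$ or
$\SL_3(\R)/\SO_3$. For the structure theory recalled below, see
\cite{Helgason}.

Write $\fg=\fk\oplus\fp$, with Cartan involution $\vartheta$ and Killing form
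$\kappa$. We use the inner product
$\langle x,y\rangle=-\frac12\kappa(x,\vartheta y)$ on $\fg$. Its restriction to
$\fp$ is the metric with $\Ric=-g$. For $v\in\fp$, the operator $\ad v$ is
symmetric, and
\begin{equation}\label{eq:einstein}
\tr\bigl((\ad v)^2|_\fp\bigr)=|v|^2.
\end{equation}
Fix a maximal abelian subspace $\fa\subset\fp$. Then
$\fp=\fa\oplus\bigoplus_\alpha\fp_\alpha$, where $\alpha$ runs over the positive
restricted roots. For $v\in\fa$, the operator $(\ad v)^2$ vanishes on $\fa$ and
acts on $\fp_\alpha$ as $\alpha(v)^2$. Put $m_\alpha=\dim\fp_\alpha$ and
$D=\sum_\alpha m_\alpha=n-r$.

Summing \eqref{eq:einstein} over an orthonormal basis of $\fa$ gives
$\sum_\alpha m_\alpha|\alpha|^2=r$. The root system is irreducible, so the
squared lengths of any two roots differ by a factor of at most four.
Consequently,
\begin{equation}\label{eq:lengths}
\frac r{4D}\ \le\ |\alpha|^2\ \le\ \frac{4r}D
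\qquad\text{for every root }\alpha.
\end{equation}
The Dynkin diagram is a tree, and the sum of the simple roots along any path
in it is a root. Counting paths, including those with one vertex, we get
\begin{equation}\label{eq:rank}
D\ge r(r+1)/2,\qquad\text{and hence}\qquad r\le\sqrt{2D}\le\sqrt{2n}.
\end{equation}

\begin{lemma}\label{lem:direction}
There is a unit vector $b_0\in\fa$ such that
$$
\prod_\alpha|\alpha(b_0)|^{m_\alpha}\ge\Bigl(\frac4{25\sqrt n}\Bigr)^n,
\qquad
\beta:=\min_\alpha|\alpha(b_0)|\ge\frac4{25}\,n^{-5/2}.
$$
\end{lemma}

\begin{proof}
Let $Z$ be a standard Gaussian vector in $\fa$. Then $b=Z/|Z|$ is independent
of $|Z|$. A standard real Gaussian variable $\xi$ satisfies
$\mathbb E|\xi|^{-1/2}=1.72\ldots$, and Jensen's inequality gives
$\mathbb E|Z|^{-1/2}\ge r^{-1/4}$. Together with \eqref{eq:lengths}, this
yields
$$
\mathbb E|\alpha(b)|^{-1/2}
=\frac{\mathbb E|\alpha(Z)|^{-1/2}}{\mathbb E|Z|^{-1/2}}
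\le1.73\,\frac{r^{1/4}}{|\alpha|^{1/2}}
\le1.73\,(4D)^{1/4}<\frac52\,n^{1/4}.
$$
Hence some unit vector $b_0$ satisfies
$$
\frac1D\sum_\alpha m_\alpha|\alpha(b_0)|^{-1/2}\le\frac52\,n^{1/4}.
$$
By the inequality of arithmetic and geometric means, the product in the
statement is at least $(4/(25\sqrt n))^D$. This gives the first bound, because
$D\le n$. The second follows by keeping a single term of the sum.
\end{proof}

For a subspace $V\subset\fp$ with orthonormal basis $v_1,\ldots,v_j$, define
$$
Q_V=\sum_{s=1}^j(\ad v_s)^2|_\fp,\qquad\text{so that}\qquad
\langle Q_Vw,w'\rangle=\sum_{s=1}^j\langle[v_s,w],[v_s,w']\rangle.
$$
By \eqref{eq:einstein}, we have $\tr Q_V=j$ and $Q_\fp=\id$. More generally, for
a symmetric operator $A$ on $\fp$, with matrix $(A_{kl})$ in an orthonormal
basis $(e_k)$, the formula
$\sum_{k,l}A_{kl}\langle[e_k,w],[e_l,w]\rangle$ defines a quadratic form in
$w$. It depends linearly and monotonically on $A$. For the orthogonal
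projection $A=P_V$ it is the form of $Q_V$, and for $A=\id$ it is $|w|^2$. It
follows that $0\le Q_V\le\id$ and that, in operator norm,
\begin{equation}\label{eq:lipschitz}
\|Q_V-Q_{V'}\|\le\|P_V-P_{V'}\|.
\end{equation}

\begin{lemma}\label{lem:tau}
Suppose that $X$ is not exceptional. There is $\tau=\tau(X)\in(0,1]$ such that,
for every nonzero subspace $V\subset\fa$, at least $2\dim V$ eigenvalues of
$Q_V$ are greater than or equal to $\tau$. If $n\ge1024$, one can take
$\tau=1/(2n)$.
\end{lemma}

\begin{proof}
Put $j=\dim V$. The operator $Q_V$ vanishes on $\fa$, and it acts on
$\fp_\alpha$ as the squared norm of the restriction $\alpha|_V$.

We first show that its rank is at least $2j$. Choose $v\in V$ such that every
root which vanishes at $v$ vanishes on $V$, and choose simple roots which are
nonnegative at $v$. Let $I$ be the set of simple roots which are positive at
$v$. The other simple roots are linearly independent and vanish on $V$, so
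$|I|\ge j$. Each path in the Dynkin diagram with an endpoint in $I$ gives a
root which is positive at $v$. The number of these paths is
$$
|I|\Bigl(r-\frac{|I|-1}2\Bigr)\ \ge\ |I|\,\frac{r+1}2.
$$
This is at least $2j$ if $r\ge3$. If $r=2$ and $j=1$, it is at least two. In
the remaining cases $j=r\le2$, and the rank of $Q_V$ is $D$. By
\eqref{eq:rank}, the inequality $D<2r$ can then hold only if $(r,n)=(1,2)$ or
$(r,n)=(2,5)$. These are the two exceptional spaces.

The $2j$th largest eigenvalue of $Q_V$ is therefore a positive continuous
function of $V$ on a compact Grassmannian. This proves the existence of $\tau$.

Now let $n\ge1024$. Since $D\ge r$, we have $D\ge512$, and \eqref{eq:rank}
gives $D\ge16r$. By \eqref{eq:lengths}, every eigenvalue of $Q_V$ is at most
$1/4$. The $2j-1$ largest eigenvalues thus have sum less than $j/2$. As
$\tr Q_V=j$, the others have sum greater than $1/2$. The largest of them is at
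least $1/(2n)$.
\end{proof}

Fix $b_0$ as in Lemma~\ref{lem:direction}, and put $\mathcal O=\Ad(K)b_0$. For
$b\in\mathcal O$, let $T_b$ be the nonnegative square root of
$(\ad b)^2|_\fp$. Its kernel $\fa_b$ is an $\Ad(K)$-translate of $\fa$. Its other
eigenvalues are the numbers $|\alpha(b_0)|$, with multiplicities $m_\alpha$. By
\eqref{eq:einstein} they are at most one. If $\Pi_b$ denotes the orthogonal
projection onto $\fa_b^\perp$, we therefore have, for all $v\in\fp$,
\begin{equation}\label{eq:Tb}
\langle T_bv,v\rangle\ge\beta\,|\Pi_bv|^2,\qquad
\langle T_bv,v\rangle\ge|T_bv|^2=|[v,b]|^2.
\end{equation}
For a Borel probability measure $\mu$ on $\mathcal O$, define symmetric
operators on $\fp$ by
\begin{equation}\label{eq:HT}
\langle Hw,w\rangle=\int\langle b,w\rangle^2\,d\mu(b),\qquad
T=\int T_b\,d\mu(b).
\end{equation}
Note that $\tr H=1$.

The following proposition is the main estimate of the paper. The idea of
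cancelling one small eigenvalue of $T$ against two small eigenvalues of $H$ is
due to Connell--Farb \cite{CF}; see also \cite{LW}. We need the dependence of
the constant on $X$, and we give an independent proof.

\begin{proposition}\label{prop:det}
Suppose that $X$ is not exceptional, and let $\tau$ be as in
Lemma~\ref{lem:tau}. For every $\mu$ we have
$\sqrt{\det H}\le J(X)\det T$, where
$$
J(X)=e\,\Bigl(\frac{25}4\Bigr)^n\bigl(100\,e\,n^{11/2}\tau^{-3}\bigr)^r.
$$
\end{proposition}

\begin{proof}
Let $\lambda_1\le\cdots\le\lambda_n$ be the eigenvalues of $T$, with orthonormal
eigenvectors $v_1,\ldots,v_n$. Let $\eta_1\le\cdots\le\eta_n$ be the eigenvalues
of $H$. Set
$$
\delta=\frac{\beta\tau^2}{4(r+1)},\qquad L=\frac{2r}\tau,
$$
and let $j$ be the number of indices $i$ with $\lambda_i<\delta$.

\emph{Small eigenvectors lie close to a flat.}
Let $1\le i\le\min(j,r+1)$, and let $V$ be the span of $v_1,\ldots,v_i$. The
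first inequality in \eqref{eq:Tb} gives
$$
\int\sum_{s=1}^i|\Pi_bv_s|^2\,d\mu(b)\le\frac1\beta\sum_{s=1}^i\lambda_s
\le\frac{\tau^2}4.
$$
Hence there is $b_1\in\mathcal O$ such that $|\Pi_{b_1}v|\le\frac\tau2|v|$ for all
$v\in V$. The orthogonal projection to $\fa_{b_1}$ is then injective on $V$, so
$i\le r$. In particular, $j\le r$.

Let $V'\subset\fa_{b_1}$ be the image of $V$. The spaces $V$ and $V'$ have the
same dimension, and every unit vector of $V$ is within $\tau/2$ of $V'$. Thus
$\|P_V-P_{V'}\|\le\tau/2$. By Lemma~\ref{lem:tau}, the operator $Q_{V'}$ has at
least $2i$ eigenvalues greater than or equal to $\tau$. Let $W$ be the sum of
the eigenspaces of $Q_V$ with eigenvalues at least $\tau/2$. By
\eqref{eq:lipschitz} and the min--max principle, $\dim W\ge2i$.

\emph{Small eigenvalues of $H$.}
Keep $i\le j$, $V$ and $W$ as above. Given $w\in W$, write $w=Q_Vw'$ with
$w'\in W$. Then
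$$
\sum_{s=1}^i|[v_s,w']|^2=\langle Q_Vw',w'\rangle\le\frac2\tau|w|^2.
$$
For every $b\in\mathcal O$ we have
$\langle w,b\rangle=\sum_s\langle[v_s,w'],[v_s,b]\rangle$. The Cauchy--Schwarz
inequality and the second inequality in \eqref{eq:Tb} give
$$
\langle w,b\rangle^2\le\frac2\tau|w|^2\sum_{s=1}^i\langle T_bv_s,v_s\rangle.
$$
Integrating in $b$, we obtain $\langle Hw,w\rangle\le L\lambda_i|w|^2$ on $W$.
By the min--max principle,
$$
\eta_{2i-1}\le\eta_{2i}\le L\lambda_i\qquad(1\le i\le j).
$$
The remaining $n-2j$ eigenvalues of $H$ have sum at most one. Their product is
at most $(n-2j)^{-(n-2j)}\le(en)^{2j}n^{-n}$, where $0^0=1$. Since $j\le r$, it
follows that
\begin{equation}\label{eq:detH}
\sqrt{\det H}\le(enL)^r\,n^{-n/2}\prod_{i\le j}\lambda_i.
\end{equation}

\emph{Large eigenvalues of $T$.}
Put $\eps=\delta/n$. The function $\log\det$ is concave on positive definite
operators, and all the $T_b$ have the same spectrum. Jensen's inequality and
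Lemma~\ref{lem:direction} give
$$
\prod_{i=1}^n(\lambda_i+\eps)=\det(T+\eps)\ \ge\ \det(T_{b_0}+\eps)\ \ge\
\eps^r\Bigl(\frac4{25}\Bigr)^nn^{-n/2}.
$$
For $i\le j$ we have $\lambda_i+\eps\le2\delta\le1$. For $i>j$ we have
$\lambda_i+\eps\le(1+1/n)\lambda_i$. Therefore
\begin{equation}\label{eq:detT}
\prod_{i>j}\lambda_i\ \ge\ \frac1e\Bigl(\frac\delta n\Bigr)^r
\Bigl(\frac4{25}\Bigr)^nn^{-n/2}.
\end{equation}

Combining \eqref{eq:detH} and \eqref{eq:detT}, we get
$$
\sqrt{\det H}\le e\,\Bigl(\frac{25}4\Bigr)^n
\Bigl(\frac{en^2L}\delta\Bigr)^r\det T.
$$
Finally, \eqref{eq:rank} and Lemma~\ref{lem:direction} give
$$
\frac L\delta=\frac{8r(r+1)}{\beta\tau^3}\le\frac{16n}{\beta\tau^3}
\le100\,n^{7/2}\tau^{-3}.\qedhere
$$
\end{proof}

We now pass from this estimate to a form on $P(\Gamma)$. The construction is
the barycentric straightening of \cite{LS}, with the direction $b_0$ chosen
above.

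\begin{lemma}\label{lem:bar}
Suppose that $X$ is not exceptional. Let $\Gamma\subset G$ be a torsion-free
cocompact lattice, and put $M=\Gamma\backslash X$. There is a closed invariant
$n$-form on $P(\Gamma)$ with period $\Vol(M)$ and size at most $J(X)$.
\end{lemma}

\begin{proof}
Let $o\in X$ be the point fixed by $K$. Let $\Theta\subset\partial_\infty X$ be
the $G$-orbit of the endpoint of the ray from $o$ in the direction $b_0$. The
stabilizer $K_x$ of any point $x\in X$ acts transitively on $\Theta$. Let
$\nu_x$ be the $K_x$-invariant probability measure on $\Theta$.

For $\theta\in\Theta$, let $B_\theta$ be the Busemann function which vanishes at
$o$, and let $b_y(\theta)\in T_yX$ be the unit vector pointing to $\theta$.
Identify $T_yX$ with $\fp$ by an element of $G$. Then $b_y$ is a homeomorphism
from $\Theta$ onto $\mathcal O$. The function $B_\theta$ is smooth, and at $y$
it satisfies
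$$
\nabla B_\theta=-b_y(\theta),\qquad
\operatorname{Hess}B_\theta=T_{b_y(\theta)};
$$
see \cite{CF}.

Put $E_x=\int B_\theta\,d\nu_x(\theta)$. The measure $\nu_x$ has full support.
The kernel of the Hessian of $E_x$ at any point is therefore
$\bigcap_{b\in\mathcal O}\fa_b$. This is a proper $K$-invariant subspace of
$\fp$, so it is zero. The gradient of $E_x$ at $x$ is fixed by $K_x$, so it is
zero as well. Thus $E_x$ is strictly convex with a minimum at $x$, and hence it
is proper.

For $a\in P(\Gamma)$, let $\bary(a)$ be the unique minimum point of
$\sum_\gamma a_\gamma E_{\gamma o}$. The map $\bary:P(\Gamma)\to X$ is
equivariant, because $E_{\gamma x}\circ\gamma-E_x$ is constant. It is smooth on
each simplex $P(S)$ by the implicit function theorem. Let $\omega$ be the
pullback of the volume form of $X$ by $\bary$. It is closed and invariant. For
a smooth equivariant $p:X\to P(\Gamma)$, the map $\bary\circ p$ descends to a
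self-map of $M$ which is homotopic to the identity along geodesics. Hence
$\per(\omega)=\Vol(M)$.

It remains to estimate the size. Fix a tuple $(\gamma_0,\ldots,\gamma_q)$, and
write $\nu_j=\nu_{\gamma_jo}$ and $\Phi=\bary\circ\iota_{\boldsymbol\gamma}$. The
point $y=\Phi(t)$ is characterized by
$$
\sum_{j=0}^qt_j\int b_y(\theta)\,d\nu_j(\theta)=0.
$$
Fix an interior point $t$. Let $\mu$ be the image of $\sum_jt_j\nu_j$ under
$b_y$, and define $H$ and $T$ by \eqref{eq:HT}. Then $T$ is positive definite.
Differentiating the last identity gives, for every $w\in T_yX$, the equality
of covectors
$$
\langle T\,d\Phi,w\rangle=\sum_{j=0}^qf_j\,dt_j,\qquad
f_j=\int\langle b_y(\theta),w\rangle\,d\nu_j(\theta).
$$
By \eqref{eq:covector} and Jensen's inequality, this covector has norm at most
$\langle Hw,w\rangle^{1/2}$. Let $w_1,\ldots,w_n$ be a positively oriented
orthonormal eigenbasis of $H$. Then
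$$
(\iota_{\boldsymbol\gamma}^*\omega)_t=\frac1{\det T}\,
\langle T\,d\Phi,w_1\rangle\wedge\cdots\wedge\langle T\,d\Phi,w_n\rangle.
$$
The product of the norms of the $n$ covectors is at most $\sqrt{\det H}$.
Proposition~\ref{prop:det} now shows that $\omega$ has size at most $J(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
By \cite{Borel}, the group $G$ has a torsion-free cocompact lattice.
Lemma~\ref{lem:bar} and Proposition~\ref{prop:product}, with $m=1$, give
$$
\sigma(X)\ge\frac1{F_nJ(X)}.
$$
Since $n\ge1024$, we may take $\tau=1/(2n)$ by Lemma~\ref{lem:tau}. Then
\begin{equation}\label{eq:Jlarge}
J(X)=e\,\Bigl(\frac{25}4\Bigr)^n\bigl(800\,e\,n^{17/2}\bigr)^r,
\end{equation}
which proves part~(a).

By \eqref{eq:rank}, the last factor in \eqref{eq:Jlarge} is
$\exp(O(\sqrt n\log n))$, with an absolute implied constant. Using
\eqref{eq:stirling}, we obtain
$$
\sigma(X)\ge\Bigl(\frac4{25\sqrt{2\pi}}\Bigr)^n\sqrt{n!}\;e^{-O(\sqrt n\log n)}.
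$$
As $25\sqrt{2\pi}/4=15.66\ldots<16$, this gives the lower bound in part~(b). The
upper bound follows from Proposition~\ref{prop:upper}.
\end{proof}

\section{Proof of Theorem~\ref{thm:all}}\label{sec:4}

\subsection{The hyperbolic plane}

For $\HH^2$ the quotient $\sqrt{\det H}/\det T$ is unbounded, so we cannot use
the barycenter. We use instead an ideal triangulation with spiralling edges,
as in \cite{Thurston}, and the median of a measure with respect to it.

\begin{lemma}\label{lem:plane}
Let $M=\Gamma\backslash\HH^2$ be a closed oriented hyperbolic surface. There is
a closed invariant $2$-form on $P(\Gamma)$ with period $\Vol(M)$ and size at
most $26$.
\end{lemma}

\begin{proof}
Choose a geodesic pants decomposition of $M$. Cut each pair of pants into two
ideal triangles whose sides spiral onto its boundary. The lifts of the pants
curves and of these sides form a countable family of disjoint geodesics with
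closed union. We call them leaves. The components of their complement are
ideal triangles, and $\Gamma$ permutes them freely. Choose
$\xi\in\partial\HH^2$ which is not an endpoint of a leaf.

The vertices of a triangle $\mathsf t$ cut the circle into three open arcs
$A^0_{\mathsf t},A^1_{\mathsf t},A^2_{\mathsf t}$. Label them counterclockwise and
equivariantly. We need two facts.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item If $\mathsf t\ne\mathsf t'$, then two of the arcs of $\mathsf t$ are
contained in a single arc of $\mathsf t'$.
\item Any three distinct points of $\Gamma\xi$ lie in different arcs of exactly
one triangle.
\end{enumerate}
Fact (i) holds because each of the two triangles lies behind a side of the
other. It implies uniqueness in (ii).

For existence, let $x,y,z$ be the three points, and consider the set
$\mathcal L$ of leaves which separate $x$ from both $y$ and $z$. A geodesic ray
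ending at $x$ does not stay in one triangle or in one leaf. It therefore
crosses leaves arbitrarily far out. These leaves shrink to $x$, since otherwise
they would accumulate on a leaf ending at $x$. Thus $\mathcal L$ is nonempty.
It is linearly ordered by separation from $x$, and all its members separate
$x$ from the geodesic joining $y$ and $z$. No leaf ends at $y$ or $z$, so a
sequence in $\mathcal L$ moving away from $x$ converges to a member of
$\mathcal L$. Hence $\mathcal L$ has a member farthest from $x$. This leaf is
not a limit of leaves from the side opposite to $x$, so it bounds a triangle
on that side. By maximality, $y$ and $z$ lie behind different sides of this
triangle. This proves (ii).

For $a\in P(\Gamma)$, let $a^i_{\mathsf t}$ be the sum of the $a_\gamma$ with
$\gamma\xi\in A^i_{\mathsf t}$. The open triangle
$$
\Omega=\bigl\{(s_1,s_2):\ s_1<\tfrac12,\ s_2<\tfrac12,\ 1-s_1-s_2<\tfrac12\bigr\}
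$$
has area $1/8$. Choose a smooth function $\phi$ with compact support in
$\Omega$, with $0\le\phi\le26$ and with integral $\pi$. Define
$$
\omega=\sum_{\mathsf t}\phi(a^1_{\mathsf t},a^2_{\mathsf t})\,
da^1_{\mathsf t}\wedge da^2_{\mathsf t}.
$$
A term can be nonzero at $a$ only if all three masses $a^i_{\mathsf t}$ lie in
$(0,1/2)$. By (ii), only finitely many terms are nonzero on any given simplex
$P(S)$. Thus $\omega$ is a closed invariant form.

By (i), at most one term is nonzero at each point. Indeed, if the three masses
of $\mathsf t$ are less than $1/2$, then every other triangle has an arc of
mass greater than $1/2$. The pullback of $da^i_{\mathsf t}$ to any $\Delta^q$ has
norm at most one, by \eqref{eq:covector}. Hence $\omega$ has size at most $26$.

Finally, (ii) shows that $c_\omega(\gamma_0,\gamma_1,\gamma_2)$ equals $\pm\pi$
according to the cyclic order of $\gamma_0\xi,\gamma_1\xi,\gamma_2\xi$, and is
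zero if two of these points coincide. This is the signed area of the ideal
triangle with these vertices. Signed area is an invariant cocycle on
$\HH^2\cup\partial\HH^2$, so replacing $\xi$ by an interior point changes
$c_\omega$ by a coboundary. The resulting cocycle has value $\Vol(M)$ on $[M]$.
Lemma~\ref{lem:period} gives $\per(\omega)=\Vol(M)$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The upper bound follows from Proposition~\ref{prop:upper}.

For the lower bound, put $J(\HH^2)=26$. There is an absolute constant $C\ge1$
such that
$$
J(X_0)\le C^{\dim X_0}
$$
for every irreducible space $X_0$ other than $\SL_3(\R)/\SO_3$. In dimensions
at least $1024$ this follows from \eqref{eq:Jlarge} and \eqref{eq:rank}. In
smaller dimensions there are only finitely many irreducible spaces, and
$J(X_0)$ is finite for each of them.

Suppose first that $k=0$, and write $X=X_1\times\cdots\times X_m$ with
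irreducible factors. By the proportionality principle, $\sigma(X)$ can be
computed on any closed oriented quotient. We choose a product
$M_1\times\cdots\times M_m$, where $M_i$ is the quotient of $X_i$ by a
torsion-free cocompact lattice in the identity component of its isometry
group. Lemmas~\ref{lem:bar} and~\ref{lem:plane} provide forms with periods
$\Vol(M_i)$ and sizes at most $J(X_i)$. Proposition~\ref{prop:product} gives
$$
\sigma(X)\ \ge\ \frac1{F_n\prod_iJ(X_i)}\ \ge\ \frac1{C^nF_n}.
$$
By \eqref{eq:stirling}, this is at least $c_1^n\sqrt{n!}$ for an absolute
constant $c_1>0$.

In general, write $X=X'\times Z^k$, where $Z=\SL_3(\R)/\SO_3$ and $X'$ has no
factor $Z$. Then $\dim X'=n-5k$. We have $\sigma(Z)>0$ by \cite{Bucher07}. The
inequality $\|N_1\times N_2\|\ge\|N_1\|\|N_2\|$ of \cite{Gromov} gives
$$
\sigma(X)\ \ge\ \sigma(X')\,\sigma(Z)^k\ \ge\
c_1^{\,n-5k}\sqrt{(n-5k)!}\;\sigma(Z)^k,
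$$
where $\sigma(X')=1$ if $X'$ is a point. The theorem follows with
$c=\min\{c_1,\sigma(Z)^{1/5}\}$.
\end{proof}

\section{Volume entropy, final comments and remarks}\label{sec:5}

\subsection{Volume entropy}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Simplicial volume satisfies $\|Y\|\ge|\deg f|\,\|M\|$. Hence
Proposition~\ref{prop:upper} and Theorem~\ref{thm:all} give
$$
\sqrt{n!}\,\Bigl(\frac{h(Y)}{\sqrt n}\Bigr)^n\Vol(Y)\ \ge\
|\deg f|\;c^n\sqrt{n!}\,\Vol(M).
$$
The factors $\sqrt{n!}$ cancel. The first inequality of the corollary follows
from $h(M)\le\sqrt n$. The second follows from $h(Y)\le\sqrt n$.
\end{proof}

\subsection{Final comments and remarks}

\begin{remark}[Triangulations]
The simplicial volume is a lower bound for the number of top-dimensional
simplices in a triangulation. Thus every triangulation of a manifold $M$ as in
Corollary~\ref{cor:entropy} has at least $c^n\sqrt{n!}\,\Vol(M)$ simplices of
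dimension $n$.
\end{remark}

\begin{remark}[Finite volume]
L\"oh--Sauer \cite{LoS} proved that the ratio of Lipschitz simplicial volume to
volume is the same for any two complete nonpositively curved manifolds of
finite volume with isometric universal covers. For closed manifolds the
Lipschitz simplicial volume is the usual one. Theorems~\ref{thm:irr}
and~\ref{thm:all} therefore give the same bounds for the Lipschitz simplicial
volume of every oriented finite-volume quotient of $X$. This applies, for
example, to torsion-free subgroups of finite index in $\SL_m(\mathbb Z)$ and
$\operatorname{Sp}_{2m}(\mathbb Z)$.
\end{remark}

\begin{remark}[The exceptional factor]
Since $(n-5k)!\ge n!\,n^{-5k}$, Theorem~\ref{thm:all} gives
$\sigma(X)=\sqrt{n!}\,e^{O(n)}$ whenever $k\le n/\log n$. We have not determined
the order of $\sigma(X)$ when there are more factors $\SL_3(\R)/\SO_3$. For this
space $Q_\fa$ has rank three, and Lemma~\ref{lem:tau} requires rank four. The
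same space is excluded from the Jacobian estimate of \cite{CF}.
\end{remark}

Theorem~\ref{thm:irr} shows that $(\sigma(X)/\sqrt{n!})^{1/n}$ lies between
$1/16$ and $1$ for all irreducible spaces of large dimension. For real
hyperbolic spaces it tends to $e^{-1/2}$. This leaves the following question.

\begin{question*}
Does $(\sigma(X)/\sqrt{n!})^{1/n}$ converge for $X=\SL_m(\R)/\SO_m$ as
$m\to\infty$, and if so, what is its limit?
\end{question*}

\end{document}
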